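# UNIQUENESS FOR BIFURCATION MODELS WITH FRACTIONAL NOISE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider differential equations in $\mathbb R^d$ perturbed by a fractional Brownian motion of any index $H\in(0,1)$. For drifts in $L^q_tL^p_x$ with $q<\infty$, we prove uniqueness in law whenever $1/q+Hd/p\le 1-H$. This condition cannot be relaxed. When $d=1$, there is exactly one solution for almost every path of the noise. We also answer a question of Bass and Burdzy.

## 1. Introduction

Let $B_t$ be a fractional Brownian motion of index $H\in(0,1)$ with $B_0=0$. Bass and Burdzy (1999) studied the equations

$$\frac{dX_t}{dt}=\begin{cases}F_1(X_t)&\text{if }X_t>B_t,\\ F_2(X_t)&\text{if }X_t<B_t,\end{cases}\qquad X_0=x_0,\tag{1.1}$$

with $F_1,F_2$ bounded and Lipschitz, and

$$\frac{dX_t}{dt}=\begin{cases}\beta_1|X_t-B_t|^{\alpha_1}&\text{if }X_t<B_t,\\ \beta_2|X_t-B_t|^{\alpha_2}&\text{if }X_t>B_t,\end{cases}\qquad X_0=x_0.\tag{1.2}$$

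They treated (1.2) for $H=1/2$. They showed that (1.1) has a unique Lipschitz solution when $H\le1/2$, and asked whether this remains true for $H>1/2$.

If we put $Y=X-B$ and change the sign of $B$, then (1.2) becomes a special case of

$$Y_t=y_0+B_t+\int_0^tb(s,Y_s)\,ds.\tag{1.3}$$

We study (1.3) in $\mathbb R^d$. Our results are as follows.

(1) Suppose $b$ is in $L^q$ in time and $L^p$ in space, with $q<\infty$ and
$$\frac1q+\frac{Hd}p\le1-H.\tag{1.4}$$
Then (1.3) has a weak solution, which is unique in law. This holds for all $H$ and $d$, and equality is allowed in (1.4). If (1.4) fails, some $b$ in the class has two solutions with different laws.

(2) If $d=1$ and the same conditions hold, then for almost every path of $B$ equation (1.3) has exactly one solution, adapted or not. In particular, this is true for every bounded Borel $b$ and every $H$.

(3) Equation (1.1) has a unique Lipschitz solution for every $H$. Uniqueness holds for (1.2) whenever $\alpha_1,\alpha_2>\max(-1,1-1/H)$.

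(4) The time spent by $B+\psi$ in a set can be estimated simultaneously for all functions $\psi$ of bounded variation, including those that depend on the future of $B$.

For Brownian motion, (1.4) with strict inequality is the condition of Krylov and Röckner (2005); see Röckner and Zhao (2023) for the case of equality. Uniqueness in the sense of (2) is called path-by-path uniqueness. It was proved for Brownian motion and bounded drifts by Davie (2007), and under the Krylov–Röckner condition by Anzeletti, Lê and Ling (2023).

For $H<1/2$, Butkovsky and Mytnik (2024) proved uniqueness in law for time-independent drifts of Hölder–Besov regularity greater than $1/2-1/(2H)$. This covers $L^p$ when $Hd/p<(1-H)/2$. Butkovsky, Lê and Matsuda (2026) proved path-by-path uniqueness in all dimensions for $H<1/2$. They assume strict inequality in (1.4) and two further conditions that come from Girsanov's theorem.

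For $H>1/2$, the results of Nualart and Ouknine (2002) and Catellier and Gubinelli (2016) require $b$ to be Hölder continuous of order greater than $1-1/(2H)$. The two papers closest to ours go beyond this. Sönmez and Mishura (2026) settled the case $b=\operatorname{sign}$ for all $H$, by a monotone iteration. Butkovsky, Ling and Lucertini (2026) proved uniqueness in law for bounded time-independent $b$, and pathwise uniqueness when $d=1$, provided $H<(1+\sqrt5)/4$.

Weak existence in (1), and strong existence when $d=1$, are essentially due to Butkovsky and Gallay (2023). They also proved a version of (4) for adapted $\psi$.

We do not use a change of measure. We replace $b$ by a smooth drift on one short time interval after another, as in Lindeberg's proof of the central limit theorem. On each interval we expand to a fixed high order in the drift, and Gaussian integration by parts removes all derivatives. Repeated Gaussian integration by parts over a simplex is familiar from Davie (2007) and Baños, Nilssen and Proske (2020). A finite Gaussian expansion also appears in the work of Han (2026) on the stochastic heat equation. The point here is that each step needs only a bound on the test function. Consequently the errors simply add up, and no series has to converge.

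Section 2 contains the statements, with remarks and an example. Section 3 is devoted to occupation times and Section 4 to uniqueness in law. Section 5 treats the one-dimensional equations, and Section 6 lists open problems. The letters $c$ and $C$ denote positive finite constants that may change from line to line.

## 2. Existence and uniqueness of solutions

We work on the time interval $[0,1]$; other bounded intervals reduce to this one by scaling. The coordinates of $B$ are independent, and their increments over $[s,t]$ have variance $(t-s)^{2H}$. The drift $b:[0,1]\times\mathbb R^d\to\mathbb R^d$ is a Borel function.

Given a path of $B$, a *solution* on $[0,t]$ is a continuous function $y$ that satisfies (1.3) on $[0,t]$, with $\int_0^t|b(s,y_s)|\,ds<\infty$.

Let $\mathcal F^B_r=\sigma(B_s,s\le r)$ and $\widetilde B^r_t=B_t-E[B_t\mid\mathcal F_r^B]$. The process $\widetilde B^r$ is continuous and Gaussian, and it vanishes on $[0,r]$. We call $B$ an $(\mathcal F_t)$-fractional Brownian motion if it is adapted and $\widetilde B^r$ is independent of $\mathcal F_r$ for each $r$. This is equivalent to the usual requirement that the Brownian motion in the Volterra representation of $B$ be an $(\mathcal F_t)$-Brownian motion. A *weak solution* consists of such a $B$ and an adapted process $Y$ whose paths are a.s. solutions.

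For $1\le p,q\le\infty$ put

$$[g(t)]_p=\sup_{z\in\mathbb Z^d}\|g(t,\cdot)\|_{L^p(z+[0,1)^d)},\qquad \|g\|_{p,q}=\big\|[g(\cdot)]_p\big\|_{L^q(0,1)}.$$

This norm is nondecreasing in $p$ and $q$, and it is at most the norm of $L^q([0,1];L^p(\mathbb R^d))$. Our hypothesis on the drift is

$$\|b\|_{p,q}<\infty,\qquad q<\infty,\qquad \frac1q+\frac{Hd}p\le1-H.\tag{2.1}$$

**Theorem 2.1.** *Let $H\in(0,1)$, $d\ge1$, $y_0\in\mathbb R^d$, and assume (2.1). Then (1.3) has a weak solution, and the law of $(Y,B)$ is the same for all weak solutions.*

**Theorem 2.2.** *Let $H\in(0,1)$, $d=1$, $y_0\in\mathbb R$, and assume (2.1). With probability one, (1.3) has exactly one solution on $[0,1]$, and every solution on a shorter interval is a restriction of it. This solution is adapted to the completed filtration of $B$.*

The right side of (1.1) depends on $X$ as well as on $X-B$, so that equation needs a separate statement.

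**Theorem 2.3.** *Let $H\in(0,1)$, let $\{B_t,t\in\mathbb R\}$ be one-dimensional, and let $F_1,F_2$ be bounded and Lipschitz. For each $x_0$, with probability one, (1.1) has exactly one Lipschitz solution on $\mathbb R$.*

For a continuous function $\psi:[0,1]\to\mathbb R^d$, let $\|\psi\|$ be $|\psi_0|$ plus the total variation of $\psi$.

**Theorem 2.4.** *Suppose that*
$$\frac{1-H}q+\frac{Hd}p<1-H.\tag{2.2}$$
*There is a constant $C_0=C_0(H,d,p,q)$ with the following property. If $g:[0,1]\times\mathbb R^d\to[0,\infty]$ is Borel and $\|g\|_{p,q}<K$, then there is a random variable $R\ge0$ with $ER\le C_0$ such that, a.s.,*
$$\int_0^1g(t,B_t+\psi_t)\,dt\le K\,(C_0\|\psi\|+R)\qquad\text{for all continuous }\psi\text{ with }\|\psi\|<\infty.$$

**Remark 2.5.** Bounded Borel drifts satisfy (2.1) with $p=\infty$ and $q$ large. More generally, $q=\infty$ is allowed when (1.4) is strict, since $q$ can then be lowered. The case $q=\infty$, $Hd/p=1-H$ is not covered.

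**Remark 2.6.** Theorem 2.2 does not extend to $d=2$. For each $H>1/2$, Hess-Childs and Rowan (2026) constructed bounded planar drifts for which pathwise uniqueness fails.

**Remark 2.7.** Consider (1.2) in integrated form, with $\alpha_1,\alpha_2>\max(-1,1-1/H)$. Choose $p\ge1$ with $-\alpha_i<1/p<(1-H)/H$ for $i=1,2$. The drift, cut off outside any bounded interval, then satisfies (2.1) for large $q$. By Theorem 2.2 there is a.s. a unique solution up to explosion. If $\alpha_1,\alpha_2\le1$, Gronwall's inequality rules out explosion.

**Example 2.8.** We show that (1.4) cannot be relaxed. Examples of this kind go back to Galeati and Gerencsér (2025).

Suppose (1.4) fails, and choose $\gamma\in(0,H)$ with $\gamma(1+d/p)>1-1/q$. Let $e$ be a unit vector. Let $\chi$ be a smooth, compactly supported vector field equal to $\pm e$ on the ball of radius $1/2$ about $\pm e$. Put
$$b(t,y)=\gamma t^{\gamma-1}\chi(t^{-\gamma}y),\qquad y_0=0.$$
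Then $\|b(t,\cdot)\|_{L^p}=Ct^{\gamma-1+\gamma d/p}$, which belongs to $L^q(0,1)$.

Since $\gamma<H$, the stopping time $T=1\wedge\inf\{t>0:|B_t|\ge t^\gamma/2\}$ is a.s. positive. Both processes $\pm t^\gamma e+B_t$ solve (1.3) up to time $T$. After $T$ the drift is Lipschitz in $y$, so both have adapted continuations. Their laws are mutually singular, because $t^{-\gamma}Y_t\to\pm e$ as $t\downarrow0$.

## 3. Occupation times

From now on $\theta=Hd/p$. We begin with two Gaussian estimates. Fix a smooth function $h$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put $h_{u,v}(t)=h((t-u)/(v-u))$.

**Lemma 3.1.** *Let $d=1$, $0\le r\le u<v\le1$, and let $\ell(w)=\sum_ia_iw(t_i)$ be a finite sum with $t_i\in[0,1]$. Then*
$$\ell(h_{u,v})^2\le C(v-u)^{-2H}\operatorname{Var}\ell(\widetilde B^r),$$
*where $C$ depends only on $H$.*

**Proof.** Let $k=\sum_ia_i1_{[0,t_i]}$. By the spectral representation of $B$,
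$$\operatorname{Var}\ell(B)=c\int|\hat k(\xi)|^2|\xi|^{1-2H}d\xi.$$
Also $\ell(h_{u,v})=\int kh_{u,v}'$. Plancherel's theorem and the Cauchy–Schwarz inequality give
$$\ell(h_{u,v})^2\le C\operatorname{Var}\ell(B)\int|\widehat{h'}((v-u)\xi)|^2|\xi|^{2H-1}d\xi=C(v-u)^{-2H}\operatorname{Var}\ell(B).$$
Adding to $\ell$ a combination of evaluations at times in $[0,r]$ does not change the left side. The infimum of $\operatorname{Var}\ell(B)$ over all such changes is $\operatorname{Var}\ell(\widetilde B^r)$. $\square$

Taking $\ell(w)=w(t)$, $u=r$ and $v=t$, we obtain for each coordinate
$$c(t-r)^{2H}\le\operatorname{Var}\widetilde B^r_t\le(t-r)^{2H}.\tag{3.1}$$
Next, let $0<a\le1$ and $k\ge0$. Hölder's inequality on each cube $Q_n=n+[0,1)^d$ gives
$$\int|\phi(x+az)|\,k(z)\,dz\le Ca^{-d/p}[\phi]_p\sum_{n\in\mathbb Z^d}\sup_{Q_n}k.\tag{3.2}$$

**Proof of Theorem 2.4.** We prove a slightly more general statement. Let $[s,s+\rho]\subset[0,1]$, let $\zeta$ be an $\mathcal F_s$-measurable random vector, and put
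$$G_t=\zeta+\rho^{-H}B_{s+\rho t},\qquad\mathcal G_t=\mathcal F_{s+\rho t}.\tag{3.3}$$
We show that the theorem holds with $G$ in place of $B$, and with $C_0$ independent of $s,\rho,\zeta$. By (3.1), for $t'<t$ the law of $G_t$ given $\mathcal G_{t'}$ is normal with covariance $vI$, where $v$ is deterministic and $c(t-t')^{2H}\le v\le(t-t')^{2H}$.

We may assume that $K=1$. By monotonicity of the norms, we may also assume that $p,q<\infty$. In Steps 1–3, $g$ is finite, continuous and compactly supported. Put $f(t)=[g(t)]_p$, so that $\|f\|_{L^q}\le1$.

*Step 1.* Condition (2.2) says that $(q-1)(1-H-\theta)>\theta$, and it implies $1-1/q>\theta$. So we can fix $\eta>0$ with
$$\eta\le(q-1)(1-H-\theta-5\eta)-\theta,\qquad\eta\le1-1/q-\theta.$$
At level $j\ge0$ we use the parameters
$$\sigma=2^{-j},\qquad\delta=\sigma^\eta,\qquad\varepsilon=\delta^2\sigma^H,\qquad\Lambda=\delta^5\sigma^{H+\theta-1}.$$
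The sets $E_j=\{t\in[\sigma,1):f(t)\le\Lambda\}$ increase to $(0,1)$, and $E_0$ is empty. For $t\in I_k=[k\sigma,(k+1)\sigma)$, $1\le k<2^j$, let
$$u_j(t,x)=E[g(t,G_t+x)\mid\mathcal G_{(k-1)\sigma}],$$
defined for all $x$ as a Gaussian convolution. Put
$$J_j(\psi)=\int_{E_j}u_j(t,\psi_t)\,dt.$$
We will compare $J_{j+1}$ with $J_j$.

Let $u$ be either $u_j$ or $u_{j+1}$. The standard deviation $\sqrt v$ in the convolution is comparable to $\sigma^H$. Hence (3.2) gives
$$0\le u(t,x)\le C\sigma^{-\theta}f(t),\qquad|\nabla_xu(t,x)|\le C\sigma^{-H-\theta}f(t).\tag{3.4}$$
We also have
$$u(t,x)\le e^{C\delta}u(t,x')+C\delta f(t)\qquad\text{if }|x-x'|\le\varepsilon.\tag{3.5}$$
To see this, let $\gamma$ be the standard normal density. Passing from $x'$ to $x$ replaces $\gamma(z)$ in the convolution by $\gamma(z-y)$, where $|y|=|x-x'|/\sqrt v\le C\delta^2$. For $|z|\le1/\delta$ we have $\gamma(z-y)\le e^{C\delta}\gamma(z)$. By (3.2), the region $|z|>1/\delta$ contributes at most $C\sigma^{-\theta}e^{-c/\delta^2}f(t)\le C\delta f(t)$.

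If $t\in E_{j+1}\setminus E_j$, then $t<\sigma$ or $f(t)>\Lambda$. By (3.4) and the choice of $\eta$,
$$\int_{E_{j+1}\setminus E_j}u_{j+1}(t,\psi_t)\,dt\le C\sigma^{-\theta}\big(\sigma^{1-1/q}+\Lambda^{1-q}\big)\le C\delta.\tag{3.6}$$

*Step 2.* Put
$$\xi_k(x)=\int_{E_j\cap I_k}u_{j+1}(t,x)\,dt,\qquad\bar\xi_k(x)=\int_{E_j\cap I_k}u_j(t,x)\,dt.$$
Then $\xi_k(x)$ is $\mathcal G_{k\sigma}$-measurable, and $E[\xi_k(x)\mid\mathcal G_{(k-1)\sigma}]=\bar\xi_k(x)$. By (3.4), $0\le\xi_k\le C_1\delta^5\sigma^H$.

Let $\lambda=(C_1\delta^4\sigma^H)^{-1}$. Since $0\le\lambda\xi_k\le\delta$, we have $e^{\lambda\xi_k}\le1+\lambda e^\delta\xi_k$. Successive conditioning shows that, for every deterministic sequence $a=(a_k)$,
$$E\exp\Big(\lambda\sum_k[\xi_k(a_k)-e^\delta\bar\xi_k(a_k)]\Big)\le1.$$

Let $a_1,\dots,a_{2^j-1}$ range over the lattice $\varepsilon d^{-1/2}\mathbb Z^d$. Put $a_0=0$, $|a|_*=\sum_k|a_k-a_{k-1}|$, and
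$$R_j=\sup_a\Big(\sum_k[\xi_k(a_k)-e^\delta\bar\xi_k(a_k)]-\delta|a|_*\Big)^+.$$
Since $\lambda\delta\varepsilon=1/(C_1\delta)$,
$$Ee^{\lambda R_j}\le1+\sum_ae^{-\lambda\delta|a|_*}\le1+\Big(\sum_{n\in\mathbb Z^d}e^{-c|n|/\delta}\Big)^{2^j}\le C.$$
The last bound is uniform in $j$ because $1/\delta=2^{j\eta}$. Therefore $ER_j\le C/\lambda\le C\delta$.

*Step 3.* Given $\psi$, let $x_0=0$ and $x_k=\psi_{k\sigma}$ for $k\ge1$. Define a lattice sequence as follows. Put $a_k=a_{k-1}$ if $|x_k-a_{k-1}|\le\varepsilon$. Otherwise let $a_k$ be a lattice point nearest to $x_k$, so that $|a_k-x_k|\le\varepsilon/2$.

Suppose the second case occurs at $k$, and let $k'$ be its previous occurrence, or $0$ if there is none. Then $|x_k-x_{k'}|>\varepsilon/2$, and so $|a_k-a_{k'}|\le3|x_k-x_{k'}|$. Thus
$$|a_k-x_k|\le\varepsilon\ \text{ for all }k,\qquad|a|_*\le3\|\psi\|.$$

Replacing $\psi_t$ by $x_k$ on each $I_k$ changes $\int_{E_j}u(t,\psi_t)\,dt$ by at most $C\sigma^{1-H-\theta}\Lambda\|\psi\|\le C\delta\|\psi\|$, by (3.4). Combining this with (3.5) and (3.6), we obtain
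$$\begin{aligned}J_{j+1}(\psi)&\le e^{C\delta}\sum_k\xi_k(a_k)+C\delta(1+\|\psi\|)\\&\le e^{C\delta}\sum_k\bar\xi_k(a_k)+CR_j+C\delta(1+\|\psi\|)\\&\le e^{C\delta}J_j(\psi)+CR_j+C\delta(1+\|\psi\|).\end{aligned}$$
The numbers $\delta=2^{-j\eta}$ are summable, and $J_0=0$. Hence, for all $j$ and $\psi$,
$$J_j(\psi)\le C\Big(1+\|\psi\|+\sum_iR_i\Big).$$

The conditional mean of $G_t$ used at level $j$ is within $C2^{-jH}$ of $G_t$ in $L^1$. So, a.s. and for a.e. $t$, $u_j(t,x)\to g(t,G_t+x)$ uniformly in $x$. By bounded convergence, a.s., $J_j(\psi)\to\int_0^1g(t,G_t+\psi_t)\,dt$ for all $\psi$. Consequently, for a suitable $C_0$, the variable
$$R(g)=\sup_\psi\Big(\int_0^1g(t,G_t+\psi_t)\,dt-C_0\|\psi\|\Big)$$
satisfies $ER(g)\le C_0$. It is measurable, being a lower semicontinuous function of the path $G$.

*Step 4.* If $g_n\uparrow g$, then $R(g_n)\uparrow R(g)$. So the result extends to lower semicontinuous $g$.

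A general $g$ can be written as $\sum_ic_i1_{A_i}$, with $c_i>0$ and $A_i$ bounded Borel sets. Note that $\|1_A\|_{p,q}\le|A|^{1/\max(p,q)}$. We can therefore choose open sets $O_i\supset A_i$ such that $\bar g=\sum_ic_i1_{O_i}$ has $\|\bar g\|_{p,q}<1$. The function $\bar g$ is lower semicontinuous and $\bar g\ge g$. Take $R=R(\bar g)$. $\square$

In the rest of this section and in the next one we assume (2.1). Lowering $q$ if necessary, we arrange that
$$H+\theta=1-1/q.\tag{3.7}$$
Then $q>1$, and $(p,q)$ satisfies (2.2).

Call a drift *regular* if it is bounded, Borel, and smooth in $y$, with bounded $y$-derivatives of every order. We choose regular drifts $b_m$ and Borel functions $g,g^*$ such that
$$|b|\le g,\qquad|b_m|\le g,\qquad|b-b_m|\le2^{-m}g^*\ \text{ for }|y|\le m.\tag{3.8}$$
We also require $\|g\|_{p,q}<\infty$ and $\|g^*\|_{p^*,q}<\infty$, for some $p^*$ such that $(p^*,q)$ satisfies (2.2).

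- If $p<\infty$, take $p^*=p$ and $b_m\in C_c^\infty$ with $\|b_m-b1_{\{|y|\le m\}}\|_{p,q}\le4^{-m}$. Put $g=g^*=|b|+\sum_m2^m|b_m-b1_{\{|y|\le m\}}|$.
- If $p=\infty$, take $p^*$ large and finite. Obtain $b_m$ by mollifying $b$ in $y$ and setting it to $0$ at times when $[b(t)]_\infty$ is large, in such a way that $\|(b-b_m)1_{\{|y|\le m\}}\|_{p^*,q}\le4^{-m}$. Put $g=|b|+[b(t)]_\infty$ and $g^*=\sum_m2^m|b-b_m|1_{\{|y|\le m\}}$.

From now on $f(t)=[g(t)]_p$, with $f=0$ outside $[0,1]$. Let $Y^m$ be the solution of (1.3) with drift $b_m$. Call a path $y$ *dominated* if $\psi=y-B$ is absolutely continuous, $\psi_0=y_0$, and $|\psi'_s|\le g(s,y_s)$ for a.e. $s$.

**Lemma 3.2.** *With probability one, the following statements hold.*

*(i) There is $V<\infty$ such that $\|y-B\|\le V$ for every dominated path $y$.*

*(ii) Let $y^l$ be dominated paths with $\int_0^1|(y^l-B)'_s-b(s,y^l_s)|\,ds\to0$. Then a subsequence converges uniformly to a solution of (1.3). The sequence $Y^m$ satisfies this hypothesis.*

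*(iii) The set $\mathcal S$ of solutions on $[0,1]$ is nonempty and compact. Every solution on a shorter interval extends to an element of $\mathcal S$.*

**Proof.** (i) Since $q<\infty$, there is a partition $0=s_0<\dots<s_L=1$ with $\|g1_{[s_{i-1},s_i]}\|_{p,q}<1/(2C_0)$ for each $i$. Let $V_i$ be $|y_0|$ plus the variation of $\psi$ on $[0,s_i]$. Apply Theorem 2.4 to $g1_{[s_{i-1},s_i]}$, with $\psi$ stopped at time $s_i$. This gives
$$V_i-V_{i-1}\le V_i/2+R_i/(2C_0),$$
where $R_i$ is finite and does not depend on $y$. Now use induction on $i$.

(ii) By (3.8) and Theorem 2.4 applied to $g^*$,
$$\epsilon_m:=\sup_{\|\psi\|\le V}\int_0^1|b-b_m|(s,B_s+\psi_s)\,ds\longrightarrow0.\tag{3.9}$$
For $\psi^l=y^l-B$ and each $m$, we have
$$|\psi^l_t-\psi^l_s|\le\|b_m\|_\infty|t-s|+\epsilon_m+o(1)\qquad\text{as }l\to\infty,$$
uniformly in $s,t$. Thus the sequence is equicontinuous. A subsequence converges to some $y$ with $\|y-B\|\le V$, and along it
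$$\limsup_l\int_0^1|b(s,y^l_s)-b(s,y_s)|\,ds\le2\epsilon_m$$
for every $m$. Hence $y$ is a solution. The assertion about $Y^m$ follows from (3.9).

(iii) Apply (ii) to the sequence $Y^m$, to sequences in $\mathcal S$, and to the paths that follow a given solution up to time $t$ and then move with drift $b_m$. $\square$

Fix $\nu<\infty$ so large that $(p,\tilde q)$ satisfies (2.2), where $1/\tilde q=1/q+1/\nu$. In particular, $\tilde q>1$.

**Lemma 3.3.** *There are $\rho_0>0$ and $C$ with the following property. Let $U$ be an adapted process with dominated paths, let $I\subset[0,1]$ be an interval of length $\rho\le\rho_0$, and let $k\ge0$ be a Borel function on $I$. Then*
$$E\int_Ik(r)g(r,U_r)\,dr\le C\rho^{H-1/\nu}\|f\|_{L^q(I)}\|k\|_{L^\nu(I)}.$$

**Proof.** Let $I=[s,s+\rho]$, and define $G$ by (3.3) with $\zeta=\rho^{-H}(U_s-B_s)$. Put
$$\psi_t=\rho^{-H}U_{s+\rho t}-G_t,\qquad\hat g(t,x)=\rho^{1-H}g(s+\rho t,\rho^Hx).$$
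Then $\psi_0=0$ and $|\psi'_t|\le\hat g(t,G_t+\psi_t)$. By (3.7), $[\hat g(t)]_p\le C\rho^{1/q}f(s+\rho t)$. Hence $\|\hat g\|_{p,q}\le C\|f\|_{L^q(I)}$.

Choose $\rho_0$ so that this is always less than $1/(2C_0)$. Theorem 2.4 for $G$ gives $\|\psi\|\le\|\psi\|/2+R/(2C_0)$, and therefore $E\|\psi\|\le1$.

The integral in the lemma equals $\rho^H\int_0^1k(s+\rho t)\hat g(t,G_t+\psi_t)\,dt$. By Hölder's inequality,
$$\|k(s+\rho\,\cdot)\hat g\|_{p,\tilde q}\le C\rho^{-1/\nu}\|k\|_{L^\nu(I)}\|f\|_{L^q(I)}.$$
Apply Theorem 2.4 again, this time with exponents $(p,\tilde q)$. $\square$

## 4. Uniqueness in law

In the first two lemmas we fix $0\le t'<t\le1$ with $t-t'\le\rho_0$, and an adapted process $U$ with dominated paths. For $t'<r<t$ define
$$K_0(r)=(t-r)^{-H},\qquad K_j(r)=\int_r^t(s-r)^{-1+1/q}f(s)K_{j-1}(s)\,ds.$$

**Lemma 4.1.** *Suppose that $\int_{t-\rho}^tf^q\le M\rho$ for all $0<\rho\le t-t'$. Then, for $j\ge0$,*
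$$\int_{t'}^tE[g(r,U_r)]K_j(r)\,dr\le C_j\,\big(M(t-t')\big)^{(j+1)/q},$$
*where $C_j$ does not depend on $t',t,M$ or $U$.*

**Proof.** Let $I_\rho=(t-\rho,t-\rho/2]$. We claim that
$$\|K_j\|_{L^\nu(I_\rho)}\le C_j\rho^{1/\nu-H}(M\rho)^{j/q},\qquad0<\rho\le t-t'.\tag{4.1}$$
This is clear for $j=0$. If it holds for $j-1$, Hölder's inequality and (3.7) give
$$\|fK_{j-1}\|_{L^{\tilde q}(I_\rho)}\le C\rho^{1/\nu-H}(M\rho)^{j/q},\qquad\|fK_{j-1}\|_{L^1(I_\rho)}\le C\rho^\theta(M\rho)^{j/q}.$$
For $r\in I_\rho$, split the integral defining $K_j(r)$ at $s=t-\rho/4$.

By the Hardy–Littlewood–Sobolev inequality (Stein (1970), Chapter V), convolution with $|s|^{-1+1/q}$ maps $L^{\tilde q}(\mathbb R)$ boundedly into $L^\nu(\mathbb R)$. So the first part obeys (4.1).

In the second part, $s-r\ge\rho/4$. Summing the $L^1$ bound over $I_{2^{-i}\rho}$, $i\ge2$, shows that this part is at most $C\rho^{-H}(M\rho)^{j/q}$. This proves (4.1).

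By Lemma 3.3 and (4.1), the integral in the lemma, restricted to $I_\rho$, is at most $C(M\rho)^{(j+1)/q}$. Sum over $\rho=2^{-i}(t-t')$, $i\ge0$. $\square$

Now fix $m$. Let $\Phi(w)$ be a Borel function of the restriction of a path $w$ to $[0,t']\cup[t,1]$, with $|\Phi|\le1$. Assume that $x\mapsto\Phi(w+x1_{[t,1]})$ is smooth, with derivatives of each order bounded uniformly in $w$.

For a functional $\Psi$ and $t'<r<t$, let $D_r\Psi(w)$ be the gradient at $x=0$ of $x\mapsto\Psi(w+x1_{(r,1]})$. Starting from $\Phi$, define recursively
$$\Phi_{r,s_1,\dots,s_j}(w)=b_m(r,w_r)\cdot D_r\Phi_{s_1,\dots,s_j}(w),\qquad t'<r<s_1<\dots<s_j<t.$$
Let $U^{[r]}$ be the process $U$ with its drift switched off at time $r$, that is,
$$U^{[r]}_u=U_{u\wedge r}+B_u-B_{u\wedge r}.$$
Finally, put $\Gamma_0(r)=D_r\Phi(U^{[r]})$ and
$$\Gamma_j(r)=\int_{r<s_1<\dots<s_j<t}D_r\Phi_{s_1,\dots,s_j}(U^{[r]})\,ds_1\cdots ds_j.$$
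These quantities are bounded by constants that depend on $m$ and $\Phi$. Their conditional expectations satisfy a much better estimate.

**Lemma 4.2.** *We have $|E[\Gamma_j(r)\mid\mathcal F_r]|\le C_jK_j(r)$, where $C_j$ depends only on $j,H,d,p$.*

**Proof.** Fix $r=s_0<s_1<\dots<s_j<s_{j+1}=t$, and put $\Delta_l=s_{l+1}-s_l$. The derivative $D_{s_l}$ does not act on $b_m(s_{l'},w_{s_{l'}})$ when $l'\le l$. Therefore each coordinate of $D_r\Phi_{s_1,\dots,s_j}$ is a sum of $d^j$ terms of the form
$$D^{i_0}_{s_0}D^{i_1}_{s_1}\cdots D^{i_j}_{s_j}\Psi,\qquad\Psi(w)=\Phi(w)\prod_{l=1}^jb_m^{i_l}(s_l,w_{s_l}),\tag{4.2}$$
where superscripts denote coordinates.

The process $U^{[r]}$ is the sum of an $\mathcal F_r$-measurable path and of $\widetilde B^r$, which is independent of $\mathcal F_r$. So it suffices to estimate the mean of (4.2) at $w+\widetilde B^r$, uniformly over deterministic $w$.

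Let $h_l=h_{s_l,s_{l+1}}$. By Lemma 3.1 there is $a=a(j,H)\in(0,1]$ such that, for each coordinate of $B$ and each $\ell$,
$$a^2\sum_{l=0}^j\Delta_l^{2H}\ell(h_l)^2\le\operatorname{Var}\ell(\widetilde B^r).$$
Hence $\widetilde B^r$ has the same law as
$$B'+a\sum_{l=0}^j\Delta_l^Hh_lN_l,$$
where $N_0,\dots,N_j$ are independent standard normal vectors and $B'$ is an independent centered Gaussian process. The increments of $B'$ have no larger variance than those of $\widetilde B^r$, so $B'$ may be taken continuous. We condition on $B'$ and absorb it into $w$.

The functional $\Psi$ depends only on times in $[0,t']\cup\{s_1,\dots,s_j\}\cup[t,1]$. On this set, $h_l=1_{(s_l,1]}$. Thus $D^i_{s_l}$ acts as $(a\Delta_l^H)^{-1}\partial/\partial N^i_l$. We integrate by parts once in each $N_l$ and use $|\Phi|\le1$. The mean of (4.2) is then at most, in absolute value,
$$\prod_{l=0}^j(a\Delta_l^H)^{-1}\;E\Big[\prod_{l=0}^j|N_l|\prod_{l=1}^jg\Big(s_l,\;w_{s_l}+a\sum_{l'<l}\Delta_{l'}^HN_{l'}\Big)\Big].$$
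By (3.2),
$$\sup_xE\big[|N_{l-1}|\,g(s_l,x+a\Delta_{l-1}^HN_{l-1})\big]\le C\Delta_{l-1}^{-\theta}f(s_l).$$
Integrating out $N_j,N_{j-1},\dots,N_0$ in this order, we obtain the bound
$$C_j\,\Delta_j^{-H}\prod_{l=1}^j\Delta_{l-1}^{-H-\theta}f(s_l).$$
In view of (3.7), its integral over $s_1,\dots,s_j$ is $C_jK_j(r)$. $\square$

**Proof of Theorem 2.1.** Let $(Y,B)$ be a weak solution. Let $\mathcal T$ be the set of $t\in(0,1)$ for which
$$M(t)=\sup_{\rho>0}\rho^{-1}\int_{t-\rho}^tf^q<\infty.$$
This set has full measure by the Hardy–Littlewood maximal theorem. Fix a finite set $T\subset\mathcal T$, and let $\varphi(w)$ be a smooth, compactly supported function of $(w_t)_{t\in T}$ with $|\varphi|\le1$. We will show that
$$E\varphi(Y)=\lim_{m\to\infty}E\varphi(Y^m).\tag{4.3}$$
The right side does not depend on the weak solution, so (4.3) determines the law of $Y$. Since (1.3) expresses $B$ as a Borel function of $Y$, uniqueness follows. Fix an integer $n>q$.

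*Step 1.* We construct partitions $0=t_0<\dots<t_L=\max T$ that contain $T$ and have mesh at most $\rho_0$. They will come with numbers $M_k$ such that the hypothesis of Lemma 4.1 holds on $[t_{k-1},t_k]$ with $M=M_k$. We will show that
$$\Sigma=\sum_k\big(M_k(t_k-t_{k-1})\big)^{n/q}$$
can be made arbitrarily small.

Let $1/\tau$ be a large integer, and put $\mu_i=\int_{(i-3)\tau}^{i\tau}f^q$ for $1\le i\le1/\tau$. Apply the weak type $(1,1)$ maximal inequality to $f^q1_{[(i-3)\tau,i\tau]}$. It shows that $((i-1)\tau,i\tau)$ contains a point $t$ with
$$\int_{t-\rho}^tf^q\le C\mu_i\rho/\tau\qquad\text{for all }\rho\le2\tau.$$
Form the partition from $0$, the set $T$, and those chosen points that lie below $\max T$. Its mesh is at most $2\tau$, and
$$\Sigma\le C\sum_i\mu_i^{n/q}+\sum_{t\in T}(2\tau M(t))^{n/q}.$$
We have $\sum_i\mu_i\le3\|f\|_{L^q}^q$, $\max_i\mu_i\to0$, and $n/q>1$. So $\Sigma\to0$ as $\tau\to0$.

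*Step 2.* Fix such a partition and fix $m$. Let $Z^k$ be the process that equals $Y$ up to time $t_k$ and afterwards moves with drift $b_m$ and the same noise $B$. These processes are adapted and have dominated paths. Moreover, $Z^0=Y^m$ and $\varphi(Z^L)=\varphi(Y)$.

We compare $Z^k$ with $Z^{k-1}$. Put $t'=t_{k-1}$ and $t=t_k$. For a path $w$, let $Sw$ equal $w$ before time $t$ and solve
$$(Sw)_u=w_u+\int_t^ub_m(v,(Sw)_v)\,dv,\qquad u\ge t.$$
Let $\Phi(w)=\varphi(Sw)$. No point of $T$ lies in $(t',t)$, and solutions with a regular drift depend smoothly on their initial value. Hence $\Phi$ has the properties required before Lemma 4.2.

Let $U$ be either $Z^k$ or $Z^{k-1}$. In both cases,
$$\varphi(U)=\Phi(U^{[t]}),\qquad U^{[t']}=Y^{[t']}.$$
Write $\beta=(U-B)'$ and $e_r=\beta_r-b_m(r,U_r)$. On $(t',t)$ we have $e_r=(b-b_m)(r,Y_r)$ if $U=Z^k$, and $e_r=0$ if $U=Z^{k-1}$.

*Step 3.* Let $A_0=\Phi(U^{[t]})$ and, for $j\ge1$,
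$$A_j=\int_{t'<s_1<\dots<s_j<t}\Phi_{s_1,\dots,s_j}(U^{[s_1]})\,ds_1\cdots ds_j.$$
Let $A_j^0$, $j\ge0$, be the same expressions with the functionals evaluated at $Y^{[t']}$. These are identical for the two choices of $U$.

For $t'\le r\le s_1$, the paths $U^{[r]}$ and $U^{[t']}$ agree on $[0,t']$. On $[s_1,1]$ they differ by the constant $\int_{t'}^r\beta$. The chain rule gives
$$\Phi_{s_1,\dots,s_j}(U^{[s_1]})=\Phi_{s_1,\dots,s_j}(Y^{[t']})+\int_{t'}^{s_1}\beta_r\cdot D_r\Phi_{s_1,\dots,s_j}(U^{[r]})\,dr,$$
where $s_1$ is read as $t$ when $j=0$. Since $U^{[r]}_r=U_r$, integration over the simplex yields
$$A_j=A_j^0+\int_{t'}^t\beta_r\cdot\Gamma_j(r)\,dr=A_j^0+A_{j+1}+\int_{t'}^te_r\cdot\Gamma_j(r)\,dr.$$
Therefore
$$\varphi(U)=\sum_{j=0}^{n-1}A_j^0+\sum_{j=0}^{n-2}\int_{t'}^te_r\cdot\Gamma_j(r)\,dr+\int_{t'}^t\beta_r\cdot\Gamma_{n-1}(r)\,dr.$$
All terms are integrable, by Lemma 3.3 with $k=1$.

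Take expectations and subtract the identities for the two choices of $U$. The terms $A_j^0$ cancel. The vectors $e_r$ and $\beta_r$ are $\mathcal F_r$-measurable, and $|\beta_r|\le g(r,U_r)$. Lemmas 4.2 and 4.1 now give
$$|E\varphi(Z^k)-E\varphi(Z^{k-1})|\le C\sum_{j=0}^{n-2}\int_{t'}^tE\big[|b-b_m|(r,Y_r)\big]K_j(r)\,dr+C\big(M_k(t-t')\big)^{n/q}.$$
Here $C$ does not depend on $m$ or on the partition.

By Theorem 2.4, $g^*(r,Y_r)<\infty$ for a.e. $(r,\omega)$. So (3.8) shows that $|b-b_m|(r,Y_r)\to0$ a.e. This quantity is at most $2g(r,Y_r)$. By Lemma 4.1 and dominated convergence, the integrals tend to $0$ as $m\to\infty$. Summing over $k$, we obtain
$$\limsup_{m\to\infty}|E\varphi(Y)-E\varphi(Y^m)|\le C\Sigma.$$
Together with Step 1, this proves (4.3).

*Step 4.* It remains to prove existence. By Lemma 3.2, the sequence $Y^m$ is a.s. relatively compact, so the laws of $(Y^m,B)$ are tight. Let $(Y,B)$ be a limit in law along a subsequence. Lemma 3.2(i) and lower semicontinuity of the variation give $\|Y-B\|<\infty$ a.s.

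The functional
$$\Theta_l(y,w)=1\wedge\sup_t\Big|y_t-y_0-w_t-\int_0^tb_l(s,y_s)\,ds\Big|$$
is continuous, and $\limsup_m\Theta_l(Y^m,B)\le\epsilon_l$ by (3.9). Hence $E\Theta_l(Y,B)\to0$ as $l\to\infty$. By Theorem 2.4 and (3.8), $\int_0^1|b-b_l|(s,Y_s)\,ds\to0$ a.s. Thus $Y$ solves (1.3).

Finally, $\widetilde B^r$ is independent of the restriction of $(Y^m,B)$ to $[0,r]$. It is a Borel function of $B$, and the law of $B$ does not depend on $m$. Approximating bounded Borel functions of $B$ in $L^1$ by continuous ones shows that this independence passes to the limit. So $(Y,B)$ is a weak solution relative to its own filtration. $\square$

## 5. Maximal and minimal solutions

In this section $d=1$. Deducing pathwise uniqueness from uniqueness in law by taking the maximum of two solutions is a classical device; see Revuz and Yor (1991), Chapter IX. Lemma 3.2 allows us to apply it to all solutions at once.

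**Proof of Theorem 2.2.** We work on the event of Lemma 3.2. If $y,z\in\mathcal S$, then $y-z$ is absolutely continuous, and
$$((y-z)^+)'=1_{\{y>z\}}(y-z)'\quad\text{a.e.}$$
It follows that $y\vee z$ and $y\wedge z$ belong to $\mathcal S$. Since $\mathcal S$ is compact, $\int_0^1y_t\,dt$ attains its maximum on $\mathcal S$ at some $Y^+$. Comparing $Y^+$ with $Y^+\vee y$, we see that $Y^+\ge y$ for all $y\in\mathcal S$. In the same way there is a smallest solution $Y^-$.

Every solution on $[0,t]$ extends to $[0,1]$. Hence $Y^+_t>a$ if and only if some solution $y$ on $[0,t]$ has $y_t>a$. The pairs $(w,y)\in C[0,t]^2$ such that $y$ solves the equation driven by $w$ and $y_t>a$ form a Borel set. Its projection on the first factor is analytic, and therefore universally measurable. So $Y^+$ is adapted to the completed filtration of $B$, and the same is true of $Y^-$.

Thus $Y^+$ and $Y^-$ are weak solutions, and they have the same law by Theorem 2.1. Since $Y^-\le Y^+$, they coincide a.s. $\square$

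For (1.1) we need a density bound. We use the representation of Mandelbrot and Van Ness (1968),
$$B_t=B^0_t+c_H\int_0^t(t-s)^{H-1/2}\,dW_s,\qquad t\ge0.$$
Here $W$ is a two-sided Brownian motion, and $B^0$ depends only on $\{W_s,s\le0\}$. Let $\kappa=\max(H,1/2)$.

**Lemma 5.1.** *Let $u$ be progressively measurable for the filtration of $W$, with $|u|\le M$, and let $z\in\mathbb R$. For $0<t\le1$, the variable $z+B_t+\int_0^tu_s\,ds$ has a density bounded by $C(H,M)\,t^{-\kappa}$.*

**Proof.** Fix $t$. For $0\le r\le t$ let
$$N_r=z+B^0_t+c_H\int_0^r(t-s)^{H-1/2}dW_s+\int_0^ru_s\,ds.$$
The increment of the martingale part over $[s,r]$ has variance
$$v(s,r)=c_H^2\int_s^r(t-x)^{2H-1}dx\ge c(r-s)^{2\kappa}.$$
Let $P_v$ denote convolution with the centered normal density of variance $v$. Fix $\varepsilon>0$, and let $D(r)\le\varepsilon^{-1/2}$ be the supremum of the density obtained by applying $P_\varepsilon$ to the law of $N_r$. For $\phi\in C_c^\infty$, Itô's formula gives
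$$EP_\varepsilon\phi(N_r)=EP_{v(0,r)+\varepsilon}\phi(N_0)+\int_0^rE\big[u_s(P_{v(s,r)+\varepsilon}\phi)'(N_s)\big]ds.$$
We have $|(P_{v+\varepsilon}\phi)'|\le P_\varepsilon|(P_v\phi)'|$ and $\|(P_v\phi)'\|_{L^1}\le v^{-1/2}\|\phi\|_{L^1}$. Therefore
$$D(r)\le Cr^{-\kappa}+C\int_0^r(r-s)^{-\kappa}D(s)\,ds.$$
Since $\kappa<1$, the singular Gronwall inequality (Henry (1981), Section 7.1) gives $D(t)\le Ct^{-\kappa}$, with $C$ independent of $\varepsilon$. Let $\varepsilon\to0$. $\square$

The logarithmic functional in the next proof is borrowed from the theory of flows of Sobolev vector fields; see Crippa and De Lellis (2008).

**Proof of Theorem 2.3.** By scaling and time reversal, it suffices to work on $[0,1]$. Let $M$ bound $|F_1|$, $|F_2|$ and their Lipschitz constants.

Apply Theorem 2.4 with $g=\infty$ on $\{y=0\}$ and $g=0$ elsewhere. It shows that, a.s., every Lipschitz function meets $B$ in a set of times of measure zero. So the Lipschitz solutions of (1.1) are exactly the solutions of
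$$X_t=x_0+\int_0^t\big[F_1(X_s)1_{\{X_s>B_s\}}+F_2(X_s)1_{\{X_s\le B_s\}}\big]ds.$$
They all have Lipschitz constant at most $M$.

Under uniform convergence, the integrands converge at every time when the limit differs from $B$. Hence the set of solutions is compact. The same argument produces a solution from any initial point: interpolate linearly between $F_1$ and $F_2$ on $|X-B|\le1/n$, and pass to the limit. As in the proof of Theorem 2.2, there are largest and smallest solutions $X^+$ and $X^-$, and they are adapted. The existence of adapted extremal solutions is also contained in Theorem 2.2 of Bass and Burdzy (1999).

Let $D=X^+-X^-$. Then
$$D'_t\le MD_t+2M1_{\{X^-_t\le B_t\le X^+_t\}}\quad\text{for a.e. }t.$$
Put $X^\lambda=X^-+\lambda D$ for $0\le\lambda\le1$, and fix $\varepsilon>0$. If $X^-_t\le B_t\le X^+_t$, the set of $\lambda$ with $|B_t-X^\lambda_t|\le\varepsilon$ has measure at least $\varepsilon/(D_t+\varepsilon)$. Dividing the differential inequality by $D_t+\varepsilon$ and integrating, we obtain
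$$\sup_{t\le1}\log\Big(1+\frac{D_t}\varepsilon\Big)\le M+\frac{2M}\varepsilon\int_0^1\!\!\int_0^11_{\{|B_t-X^\lambda_t|\le\varepsilon\}}\,d\lambda\,dt.$$
Each $X^\lambda$ is adapted and has Lipschitz constant at most $M$. By Lemma 5.1, the expectation of the right side is bounded uniformly in $\varepsilon$. Letting $\varepsilon\to0$ gives $D\equiv0$ a.s. $\square$

## 6. Open problems

The following questions are not settled by our methods.

(i) Do Theorems 2.1 and 2.2 hold for time-independent $b\in L^p$ at the endpoint $Hd/p=1-H$? Condition (2.2) fails there.

(ii) Let $H<1/2$ and $d\ge2$. For which $p$ and $q$ satisfying (1.4) is the solution of Theorem 2.1 always a strong solution?

(iii) Is there a common generalization of Theorems 2.2 and 2.3, with a drift that is Lipschitz in $X$ and only measurable in $X-B$?
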